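\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{Rqs}[thm]{Remarks}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\z}{\mathfrak{z}}
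\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{The Dixmier map on sheets and Slodowy slices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use Slodowy slices to study the primitive ideals and the multiplicities attached to adjoint orbits of a complex semisimple Lie algebra. We prove that the Dixmier map of every sheet is injective, and that it is a homeomorphism onto its image. We also prove Losev's conjecture that two orbits lie in the same birational sheet if and only if their coordinate rings are isomorphic as modules over the group. Finally, we show that Losev's orbit method map, known to be injective in the classical types, fails to be injective in each exceptional type. One integer read on the slice separates the points of its fibres.
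\end{abstract}

\section{Introduction}

Let $\g$ be a complex semisimple Lie algebra with adjoint group $G$ and enveloping algebra $U$. We identify $\g$ with $\g^*$ by the Killing form. Given a parabolic subalgebra $\pp=\lf\oplus\nf$ and an element $\xi$ of the centre $\z$ of $\lf$, put
\begin{equation}\label{verma}
I_{\lf}(\xi):=\Ann_U\bigl(U\otimes_{U(\pp)}\C_{\xi-\rho_{\nf}}\bigr),
\end{equation}
where $\rho_{\nf}$ is half the sum of the roots of $\nf$. This is a primitive ideal. Dixmier's version of the orbit method attaches it to the dense orbit $\Od_\xi$ of $G.(\xi+\nf)$. As $\xi$ varies, these orbits fill a \emph{sheet}, that is, a maximal irreducible subset of $\g$ made of orbits of one dimension. The sheets obtained in this way are called Dixmier sheets.

\medskip

The assignment $\Od_\xi\mapsto I_\lf(\xi)$ has been studied along two lines.

The first one treats a sheet at a time. For $\g=\mathfrak{sl}_n$, the assignment is well defined by a theorem of Borho \cite{Bo1} and injective by a theorem of Borho and Jantzen \cite{BJa}. In other types an orbit may lie in several sheets and receive several ideals, but each Dixmier sheet $S$ still has a well-defined \emph{Dixmier map} $S/G\to\Prim U$ \cite{Bo3}. Its topological behaviour is studied by Borho and Joseph in \cite{BJo}, where its injectivity remains a conjecture. Infinitesimal characters do not suffice to decide the matter, even for $\mathfrak{sl}_3$.

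The second line is due to Losev \cite{Lo3}. He partitions $\g$ into \emph{birational sheets} and uses quantizations of symplectic singularities to define a single map $J:\g/G\to\Prim U$. He proves that $J$ is injective when $\g$ is classical. In that case its image was determined by Topley \cite{To}. Losev also observes that the $G$-module $\C[\Od]$ is constant along a birational sheet, a property which fails for ordinary sheets \cite{BK2}, and he conjectures the converse \cite[Remark~4.11]{Lo3}. Ambrosio and Costantini proved this conjecture for spherical orbits \cite{AC}. More recently, Fr\"uh \cite{Fr} studied multiplicities of orbits and of the ideals $J(\Od)$ on non-singular sheets, by means of the finite group acting on Katsylo's slice \cite{Ka}.

As far as we know, three questions were left open: injectivity on a sheet, injectivity of $J$ in the exceptional types, and Losev's conjecture for arbitrary orbits. We answer all three.

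\medskip

Our guide is the paper of Bulois and Hivert \cite{BH}. They show that induction can be described inside a Slodowy slice with no reference to a parabolic subalgebra, using only the smoothness of the action map and the contraction of the slice. In Section~\ref{secslice} we apply these two tools to the whole family of orbits induced from a given datum. Over the slice, this family becomes a product $\z\times F$, where $F$ is a finite transitive set under the component group $A$ of a nilpotent centralizer (Proposition~\ref{product}). Our questions then become questions on the stabilizers of points of $F$. The main property is that any two of these are conjugate in the group they generate (Proposition~\ref{pronormal}).

In Section~\ref{secdix} we show that the product decomposition survives quantization. For every sheet $S$, Dixmier or not, we obtain in Theorem~\ref{main}:
\begin{itemize}
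\item The Dixmier map of $S$ is injective.
\item Its image is a locally closed subset of $\Prim U$, which we describe.
\item It is a homeomorphism from $S/G$ onto this image.
\end{itemize}
The idea of recovering a quantization from its restriction to the slice is Losev's. When $A$ is abelian, and so for classical $\g$, the first item can be extracted from his arguments in \cite[\S5]{Lo3}. The additional difficulty comes from the groups $\Sy_3$, $\Sy_4$ and $\Sy_5$.

Section~\ref{secbir} deals with birational sheets. We prove Losev's conjecture in Section~\ref{secmult} (Theorem~\ref{mult}). In Section~\ref{secJ} we show that $J$ is not injective in any of the five exceptional types. We also show that an orbit of a simple Lie algebra is determined by its ideal together with the number of its points in the slice (Theorem~\ref{fibres}).

\section{Induced families and Slodowy slices}\label{secslice}

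We first fix notation. Varieties carry the Zariski topology. A \emph{cover} of an orbit $\Od$ is a finite equivariant map $\Ot\to\Od$ from a homogeneous $G$-space, and $\Aut(\Ot/\Od)$ is its group of equivariant deck transformations.

For an $\mathfrak{sl}_2$-triple $(e,h,f)$, possibly zero, let $\E:=e+\g^f$ be the Slodowy slice. Let $Q$ be the centralizer of the triple in $G$ and let
\[A:=Q/Q^\circ=G^e/(G^e)^\circ .\]
If $\g$ is simple, then $A$ is abelian or is one of $\Sy_3,\Sy_4,\Sy_5$, and it is abelian in the classical types. The group $\Sy_4$ occurs only for the orbit $F_4(a_3)$, and $\Sy_5$ only for $E_8(a_7)$. These two orbits are distinguished, with $\dim\g^e=12$ and $40$ respectively \cite[\S6.1, \S8.4]{CM}.

The following standard facts are those on which slice induction rests, see \cite[\S7.4]{Sl} and \cite[\S2]{BH}.

\begin{lm}\label{tools}
\begin{enumerate}[(i)]
\item The action map $G\times\E\to\g$ is smooth. Hence $\E$ is transverse to the orbits it meets, and these have dimension at least $\dim G.e$.
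\item For $t\in\C^*$, let $\kappa_t$ act by $t^{2-i}$ on the $i$-eigenspace of $\ad h$. Then $t\mapsto t^{-2}\kappa_t$ is a one-parameter subgroup of $G$. The maps $\kappa_t$ commute with $Q$, preserve $\E$, and contract it to $e$ as $t\to0$.
\end{enumerate}
\end{lm}

\begin{defi}\label{datum}
A \emph{datum} is a pair $\delta=(\lf,\Od_\lf)$ formed by a Levi subalgebra and a nilpotent orbit of it. Let $\z$ be the centre of $\lf$ and $X_\lf$ the normalization of $\overline{\Od_\lf}$. Choose a parabolic subalgebra $\pp=\lf\oplus\nf$, with groups $L\subset P$. Then $P$ acts on $(\z\times X_\lf)\times_\lf\pp\cong\z\times X_\lf\times\nf$, and the \emph{induced family} of $\delta$ is
\[Y:=G\times^P(\z\times X_\lf\times\nf).\]
It comes with a proper equivariant map $\pi:Y\to\g$ and with a projection to $\z$, whose fibres we denote by $Y_\xi$.
\end{defi}

We recall some facts from \cite{LS,Bo2}. The set $\pi(Y_\xi)$ is the closure of an orbit $\Od_\xi$, independent of $P$, of dimension
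\[d:=\dim Y_\xi=\dim\Od_\lf+2\dim\nf .\]
The semisimple parts of its elements are conjugate to $\xi$. It follows that $\Ot_\xi:=Y_\xi\cap\pi^{-1}(\Od_\xi)$ is the open $G$-orbit of $Y_\xi$ and is a cover of $\Od_\xi$. The pair $(\delta,\xi)$ is called \emph{birational} if this cover has degree one.

A nilpotent orbit is \emph{rigid} if it is not of the form $\Od_0$ for a proper Levi subalgebra. It is \emph{birationally rigid} if it is not of this form with $(\delta,0)$ birational. We call $\delta$ \emph{minimal} if $\Od_\lf$ is birationally rigid in $\lf$. The finite group $W_\delta:=N_G(\lf,\Od_\lf)/L$ acts faithfully on $\z$ and preserves a lattice.

By \cite[\S4 and 5.6]{Bo2}, the sheets of $\g$ are the sets $S=\bigcup_{\xi\in\z}\Od_\xi$ with $\Od_\lf$ rigid, and $\xi\mapsto\Od_\xi$ induces a bijection
\begin{equation}\label{borho}
\z/W_\delta\longrightarrow S/G .
\end{equation}
The datum of a sheet is minimal, and Dixmier sheets are those with $\Od_\lf=0$.

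From now on, a datum being given, we take $e\in\Od_0$ and put $F:=\pi^{-1}(e)$. This is the fibre of $\Ot_0\to\Od_0$ over $e$, so it is a finite transitive $A$-set. The next proposition is a form of the parameterization of slices of sheets found in \cite{Ka,IH}.

\begin{prop}\label{product}
Let $\Sigma:=\pi^{-1}(\E)$ be the scheme-theoretic preimage of the slice.
\begin{enumerate}[(i)]
\item The map $\Sigma\to\E$ is finite and $\C[\Sigma]=\C[Y]\otimes_{\C[\g]}\C[\E]$.
\item There is an isomorphism $\Sigma\cong\z\times F$ over $\z$. Under it, $Q$ acts only on $F$, and $\kappa_t$ acts only on $\z$, by $t^2$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Dilations act on $\z\times X_\lf\times\nf$ and commute with $P$. So $\kappa_t$ lifts to $Y$ and preserves $\Sigma$. The subset of $\E$ over which the proper map $\Sigma\to\E$ is finite is open, is $\kappa_t$-stable and contains $e$. By Lemma~\ref{tools}(ii) it is all of $\E$.

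The pull-back of $Y$ along the flat map $G\times\E\to\g$ is $G\times\Sigma$. Flat base change gives $\C[G\times\Sigma]=\C[Y]\otimes_{\C[\g]}\C[G\times\E]$. Restricting to $1\in G$ yields the formula.

(ii) By Lemma~\ref{tools}(i), the only orbit of $\overline{\Od_\xi}$ which can meet $\E$ is $\Od_\xi$. Hence $\Sigma$ lies in $\bigcup_\xi\Ot_\xi$, which lies in the smooth open subset $G\times^P(\z\times\Od_\lf\times\nf)$ of $Y$. Each map $\Ot_\xi\to\g$ is transverse to $\E$, and $\E$ has codimension $d$. Therefore $\Sigma$ is smooth of pure dimension $\dim\z$, and the fibres of $\Sigma\to\z$ are finite and reduced. So this map is \'etale. Its fibre over $0$ is $F$, since $\Od_0\cap\E=\{e\}$.

By (i), the grading of $\C[\Sigma]$ defined by $\kappa_t$ is bounded below. As $\C[\Sigma]/\z^*\C[\Sigma]=\C[F]$ is finite-dimensional, the graded Nakayama lemma shows that $\Sigma\to\z$ is finite. A finite \'etale cover of $\z$ is trivial. Thus each component of $\Sigma$ maps isomorphically to $\z$ and contains exactly one point of $F$. The statements on $Q$ and $\kappa_t$ follow.
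\end{proof}

\begin{cor}\label{trace}
\begin{enumerate}[(i)]
\item The map $\pi$ sends $\{\xi\}\times F$ onto $\Od_\xi\cap\E$. It does so bijectively if and only if $(\delta,\xi)$ is birational.
\item The bijection \eqref{borho} is a homeomorphism for the quotient topologies.
\end{enumerate}
\end{cor}

\begin{proof}
The set $\{\xi\}\times F$ is the full preimage of $\Od_\xi\cap\E$ in $\Ot_\xi$, which gives (i).

The map $G\times(S\cap\E)\to S$ is smooth by base change and surjective by (i). So a $G$-stable subset $C\subset S$ is closed if and only if $C\cap\E$ is closed in $S\cap\E$. The map $\z\times F\to S\cap\E$ is finite and surjective, and the preimage of $C\cap\E$ is $\{\xi\mid\Od_\xi\subset C\}\times F$. This proves (ii).
\end{proof}

We shall use the following results of Losev \cite[\S2 and \S4]{Lo3}, which build on work of Namikawa \cite{Na}. See also \cite[Chapters 2 and 7]{LMM}.

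\begin{thm}[Losev]\label{losev1}
\begin{enumerate}[(i)]
\item Every adjoint orbit is $\Od_\xi$ for a birational pair $(\delta,\xi)$ with $\delta$ minimal. This pair is unique up to conjugacy.
\item A minimal datum is determined up to conjugacy by the cover $\Ot_0\to\Od_0$.
\item If $\delta$ is minimal, then $\C[Y]$ is free over $\C[\z]$, with fibre $\C[\Ot_\xi]$ at $\xi$.
\item If $\delta$ is minimal, the Namikawa Weyl group $W^0_\delta$ of $\Spec\C[\Ot_0]$ is a normal subgroup of $W_\delta$ generated by reflections of $\z$. Its fixed space is isomorphic to $H^2(\Ot_0,\C)$, and $W_\delta/W_\delta^0\cong\Aut(\Ot_0/\Od_0)$.
\end{enumerate}
\end{thm}

The \emph{birational sheet} of a minimal datum $\delta$ is the union of the $\Od_\xi$ with $(\delta,\xi)$ birational. By (i), birational sheets form a partition of $\g$.

The next lemma collects the group theory that we need.

\begin{lm}\label{groups}
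Let $A$ be a finite abelian group or one of $\Sy_3,\Sy_4,\Sy_5$. Let $H,H',\Gamma$ be subgroups of $A$.
\begin{enumerate}[(i)]
\item If $\C[A/H]\cong\C[A/H']$ as $A$-modules, then $H$ and $H'$ are conjugate.
\item If $H$ and $H'$ are conjugate in $A$, they are conjugate in $\langle H,H'\rangle$, except possibly when $A\in\{\Sy_4,\Sy_5\}$ and $|H|=2$.
\item Self-normalizing subgroups of $\Gamma$ of the same order are conjugate in $\Gamma$. The number of their orders is at most $1,2,3,5$ when $A$ is abelian, $\Sy_3,\Sy_4,\Sy_5$ respectively.
\end{enumerate}
\end{lm}

\begin{proof}
Everything is clear for abelian groups and for $\Sy_3$. The $19$ conjugacy classes of subgroups of $\Sy_5$ are listed in Table~\ref{subgroups}, where a prime marks a copy made of even permutations. The $11$ classes of subgroups of $\Sy_4$ stay distinct in $\Sy_5$.

\begin{table}[ht]
\centering
$\begin{array}{|c|c||c|c|}
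\hline
\text{Order}&\text{Subgroups}&\text{Order}&\text{Subgroups}\\ \hline
2&\Sy_2,\ \Sy_2'&1,\ 3,\ 5&1,\ C_3,\ C_5\\
4&C_4,\ \Sy_2\times\Sy_2,\ (\Sy_2\times\Sy_2)'&8,\ 10&D_8,\ D_{10}\\
6&C_6,\ \Sy_3,\ \Sy_3'&20,\ 24&C_5\rtimes C_4,\ \Sy_4\\
12&\Al_4,\ \Sy_3\times\Sy_2&60,\ 120&\Al_5,\ \Sy_5\\ \hline
\end{array}$
\caption{Subgroups of $\Sy_5$}\label{subgroups}
\end{table}

(i) The character of $\C[A/H]$ determines the order of $H$ and the cycle types occurring in $H$. These separate the classes of the table.

(ii) It is enough to treat $A=\Sy_5$. Put $\Delta:=\langle H,H'\rangle$ and write $H'=aHa^{-1}$. There is nothing to prove if $H$ is normal.

Suppose that $H$ contains a non-trivial Sylow subgroup $R$ of $A$ and is normalized by $N_A(R)$. Sylow's theorem gives $\gamma\in\Delta$ with $\gamma a\in N_A(R)$, and then $\gamma H'\gamma^{-1}=H$. The Sylow normalizers are $D_8$, $\Sy_3\times\Sy_2$ and $C_5\rtimes C_4$. So this settles the groups of order $3,5,6,8,10,20,24$ and $\Sy_3\times\Sy_2$.

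Two distinct conjugates of $\Al_4$ generate $\Al_5$ and are conjugate in it. If $|H|=4$, conjugate $H$ and $H'$ into one Sylow $2$-subgroup of $\Delta$, hence into one $D_8$. The three subgroups of order $4$ of $D_8$ are pairwise non-conjugate in $A$, so the two groups now coincide.

(iii) A nilpotent group has no proper self-normalizing subgroup. For the other $\Gamma$, the classes of proper self-normalizing subgroups have the following orders, each occurring once.
\[\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
\Sy_3&D_{10}&\Al_4&\Sy_3\times\Sy_2&C_5\rtimes C_4&\Sy_4&\Al_5&\Sy_5\\ \hline
2&2&3&4&4&6,8&6,10,12&8,12,20,24\\ \hline
\end{array}\]
Both assertions follow.
\end{proof}

The exception in (ii) is real, as the subgroups generated by $(12)$ and by $(34)$ show. We now check that it does not arise from a minimal datum.

\begin{prop}\label{pronormal}
Let $\delta$ be minimal and let $p,p'\in F$. Then the stabilizers $A_p$ and $A_{p'}$ are conjugate in the group they generate.
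\end{prop}

\begin{proof}
The datum, the group $A$ and the set $F$ are products over the simple factors of $\g$. So we may assume that $\g$ is simple. By Lemma~\ref{groups}(ii), we have to show that $H:=A_p$ does not have order $2$ when $\Od_0$ is $F_4(a_3)$ or $E_8(a_7)$. If $\lf=\g$ then $H=A$, so let $\z\neq0$.

We have $\dim\lf-\dim\Od_\lf=\dim\g^e$, which is $12$ or $40$. In type $F_4$, a Levi subalgebra with $\dim\z\geqslant3$ has dimension at most $6$. In type $E_8$ it has dimension at most $38$, unless it is of type $D_5$. In that case it has dimension $48$, and it has no nilpotent orbit of dimension $8$. Hence $\dim\z\leqslant2$.

As $e$ is distinguished, $(G^e)^\circ$ is unipotent. So $H^2(\Ot_0,\C)$ embeds in $H^2(G,\C)=0$. By Theorem~\ref{losev1}(iv), the reflection group $W_\delta^0$ fixes no non-zero vector of $\z$. Its order is thus at least $2$ if $\dim\z=1$, and at least $4$ if $\dim\z=2$. Since $W_\delta$ preserves a lattice, its order is at most $2$, respectively $12$. Now $\Aut(\Ot_0/\Od_0)=N_A(H)/H$, whence
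\begin{equation}\label{bound}
N_A(H)=H\ \text{ if }\dim\z=1,\qquad |N_A(H)/H|\leqslant3\ \text{ if }\dim\z=2 .
\end{equation}
If $|H|=2$, then $|N_A(H)/H|$ is $4$ or $6$ in $\Sy_5$, and $2$ or $4$ in $\Sy_4$. This leaves only type $F_4$ with $\dim\z=2$. Since $\dim\lf\geqslant12$, the algebra $\lf$ is then of type $B_2$ and $\Od_\lf=0$.

Let $\mf\supset\lf$ be a Levi subalgebra of type $C_3$. Inside $\mf$, the datum $(\lf,0)$ gives the moment map of $T^*\mathbb P^5$. It has degree $2$ onto the closure of the orbit $\Od_\mf$ with partition $(2,2,1,1)$, of dimension $10$. The nilradicals of all other proper parabolic subalgebras of $\mathfrak{sp}_6$ have dimension at least $6$. So $\Od_\mf$ is induced in no other way, and the datum $(\mf,\Od_\mf)$ is minimal.

This datum also induces $F_4(a_3)$. By \eqref{bound}, its stabilizers are self-normalizing in $\Sy_4$, hence of order at least $6$. Its cover thus has degree at most $4$. Inducing in stages, we get $|F|\leqslant8$, that is, $|H|\geqslant3$.
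\end{proof}

\section{Quantized slices and the Dixmier map}\label{secdix}

In this section all data are minimal. By an \emph{algebra over $U$} we mean an algebra equipped with a homomorphism from $U$. We write $\Dim$ for the Gelfand--Kirillov dimension and give $\Prim U$ the Jacobson topology.

The induced family has a quantization $\D$, see \cite[\S3 and \S5]{Lo3} and \cite[Chapter 7]{LMM}. It is a filtered $\C[\z]$-algebra over $U$ on which the adjoint action of $\g$ integrates to $G$. We have $\gr\D=\C[Y]$, graded by dilations, and $U\to\D$ induces $\pi^*$. By Theorem~\ref{losev1}(iii), $\D$ is free over $\C[\z]$, and its fibres $\D_\xi=\D_{\delta,\xi}$ satisfy $\gr\D_\xi=\C[\Ot_0]$. The same references contain the classification of these algebras.

\begin{thm}[Losev]\label{losev2}
\begin{enumerate}[(i)]
\item The filtered algebras $\D_{\delta,\xi}$ and $\D_{\delta',\xi'}$ are isomorphic over $U$ if and only if $(\delta,\xi)$ and $(\delta',\xi')$ are $G$-conjugate.
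\item The group of filtered automorphisms of $\D_\xi$ over $U$ is isomorphic to $\Aut(\Ot_\xi/\Od_\xi)$.
\end{enumerate}
\end{thm}

Let $I_\delta(\xi)$ be the kernel of $U\to\D_\xi$. It is a completely prime primitive ideal with associated variety $\overline{\Od_0}$. When $\Od_\lf=0$, the algebra $\D_\xi$ is the ring of twisted differential operators on $G/P$, normalized so that $\xi=0$ corresponds to half-forms. In that case $I_\delta(\xi)$ is the ideal \eqref{verma}, see \cite{BB}.

\begin{defi}\label{defdix}
\begin{enumerate}
\item The \emph{Dixmier map} of a sheet $S$ with datum $\delta$ is the map $S/G\to\Prim U$ sending $\Od_\xi$ to $I_\delta(\xi)$. It is well defined by \eqref{borho} and Theorem~\ref{losev2}(i).
\item Losev's \emph{orbit method map} $J:\g/G\to\Prim U$ sends an orbit to $I_\delta(\xi)$, where $(\delta,\xi)$ is its birational pair from Theorem~\ref{losev1}(i).
\end{enumerate}
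\end{defi}

The slice is quantized by the finite $W$-algebra $\W$. This is a filtered algebra with an action of $Q$ and with $\gr\W=\C[\E]$. A \emph{Harish-Chandra bimodule} is a finitely generated $U$-bimodule whose adjoint action integrates to $G$. Restriction to the slice has the following quantum counterpart, see \cite[Theorem 1.3.1 and \S3]{Lo1} and \cite[\S4]{Gi}.

\begin{thm}[Losev, Ginzburg]\label{dagger}
There is an exact monoidal functor $B\mapsto B_\dagger$ from Harish-Chandra bimodules to $Q$-equivariant $\W$-bimodules, with $U_\dagger=\W$ and the following properties.
\begin{enumerate}[(i)]
\item A good filtration of $B$ induces a filtration of $B_\dagger$, bounded below, such that $\gr B_\dagger=\gr B\otimes_{\C[\g]}\C[\E]$ with the grading given by $\kappa_t$. This is compatible with morphisms and products.
\item Let $\mathrm{HC}_e$ be the category of those $B$ whose associated variety lies in $\overline{G.e}$. For $B\in\mathrm{HC}_e$, the bimodule $B_\dagger$ is finite-dimensional. It vanishes if and only if the associated variety of $B$ does not contain $e$.
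\item The functor from $\mathrm{HC}_e$ to finite-dimensional equivariant bimodules has a right adjoint $V\mapsto V^\dagger$. The kernel and cokernel of the unit $B\to(B_\dagger)^\dagger$ are killed by $(\cdot)_\dagger$.
\end{enumerate}
\end{thm}

For a closed subset $Z\subset\z$ with its reduced structure, put $\D_Z:=\D\otimes_{\C[\z]}\C[Z]$. As $\D_Z$ is free over $\C[Z]$, the kernel of $U\to\D_Z$ is
\[I_Z:=\bigcap_{\xi\in Z}I_\delta(\xi).\]
The homomorphisms from $\W$ to $\C[\z]$ given by the next statement are of the kind studied in \cite{Lo2,Pr}.

\begin{prop}\label{qproduct}
There is a $Q$-equivariant isomorphism of algebras $(\D_Z)_\dagger\cong\C[Z\times F]$, compatible with restriction to smaller $Z$. The homomorphism $\W\to\C[Z\times F]$ has kernel $(I_Z)_\dagger$, and its target is finite over its image.
\end{prop}

\begin{proof}
Since $\pi$ is proper, $\D$ is a Harish-Chandra bimodule with a good filtration. By Theorem~\ref{dagger}(i) and Proposition~\ref{product}, $\D_\dagger$ is a filtered $\C[\z]$-algebra with
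\[\gr\D_\dagger=\C[\Sigma]=\C[\z]\otimes\C[F].\]
Here $\C[F]$ is the part of degree $0$, and there is nothing in negative degrees. Hence the lowest step of the filtration of $\D_\dagger$ is a $Q$-stable subalgebra isomorphic to $\C[F]$. Multiplication gives a homomorphism $\C[\z]\otimes\C[F]\to\D_\dagger$. It is bijective because its associated graded map is.

The algebra $\D_\dagger$ is finite over the image of $\W$, because $\C[\Sigma]$ is finite over $\C[\E]$. The remaining assertions follow from exactness.
\end{proof}

We write $\chi_\delta(\xi,p):\W\to\C$ for the character obtained by evaluation at $(\xi,p)\in\z\times F$. The map $p\mapsto\chi_\delta(\xi,p)$ is $Q$-equivariant, so its image is a transitive $A$-set. Moreover,
\begin{equation}\label{chars}
I_\delta(\xi)_\dagger=\bigcap_{p\in F}\ker\chi_\delta(\xi,p).
\end{equation}
Thus the ideal $I_\delta(\xi)$ determines the image of the map $\chi_\delta(\xi,\cdot)$. The next lemma shows that the map itself determines the algebra $\D_\xi$. It is essentially contained in \cite[\S5]{Lo3}, and we include a proof.

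\begin{lm}\label{lift}
Let $\delta$ and $\delta'$ induce the same nilpotent orbit $\Od_0$.
\begin{enumerate}[(i)]
\item For $B\in\mathrm{HC}_e$, the map $\Hom(B,\D_\xi)\to\Hom(B_\dagger,(\D_\xi)_\dagger)$ is bijective.
\item Every $Q$-equivariant isomorphism $(\D_{\delta,\xi})_\dagger\to(\D_{\delta',\xi'})_\dagger$ of algebras over $\W$ comes from an isomorphism $\D_{\delta,\xi}\to\D_{\delta',\xi'}$ of filtered algebras over $U$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) Call a finitely generated left $U$-module \emph{small} if its associated variety lies in $\overline{\Od_0}\setminus\Od_0$. This set has codimension at least $2$ in $\overline{\Od_0}$, and $\C[\Ot_0]$ is a normal domain finite over $\C[\overline{\Od_0}]$. So for $M$ small we have $\Ext^i_{\C[\g]}(\gr M,\C[\Ot_0])=0$ for $i=0,1$. The spectral sequence of a filtered resolution then gives $\Ext^i_U(M,\D_\xi)=0$ for $i=0,1$.

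The kernel and cokernel of the unit $\D_\xi\to B':=((\D_\xi)_\dagger)^\dagger$ are small. Hence $B'=\D_\xi\oplus M$ as a left module, with $M$ small. The sub-bimodule $MU$ is a finite sum of quotients of $M$, so it is small and $(MU)_\dagger=0$. By adjunction, its inclusion in $B'$ is zero. Thus the unit is an isomorphism, and (i) follows.

(ii) By (i), the given map comes from an isomorphism of bimodules $\Phi$. Consider the two morphisms $a\otimes b\mapsto\Phi(ab)$ and $a\otimes b\mapsto\Phi(a)\Phi(b)$, defined on $\D_{\delta,\xi}\otimes_U\D_{\delta,\xi}$. They agree after applying $(\cdot)_\dagger$, so they agree by (i). Hence $\Phi$ is an isomorphism of algebras over $U$.

Any two good filtrations of a $U$-module are equivalent. So there is a constant $c$ with $|\deg\Phi(a)-\deg a|\leqslant c$ for all $a\neq0$. Both associated graded algebras are domains. Applying the inequality to $a^n$ therefore gives $|\deg\Phi(a)-\deg a|\leqslant c/n$ for all $n$, and $\Phi$ preserves degrees.
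\end{proof}

\begin{prop}\label{compare}
Let $\delta$ and $\delta'$ induce the same nilpotent orbit, with finite sets $F$ and $F'$. Suppose that $\chi_\delta(\xi,p)=\chi_{\delta'}(\xi',p')=:\chi$, and that $A_p$ and $A_{p'}$ are conjugate in the stabilizer $A_\chi$. Then $(\delta,\xi)$ and $(\delta',\xi')$ are $G$-conjugate.
\end{prop}

\begin{proof}
Moving $p$ by an element of $A_\chi$, we may assume that $A_p=A_{p'}$. Then $a.p\mapsto a.p'$ is an equivariant bijection $F\to F'$ which carries $\chi_\delta(\xi,\cdot)$ to $\chi_{\delta'}(\xi',\cdot)$. It yields a $Q$-equivariant isomorphism $\C[F]\cong\C[F']$ of algebras over $\W$. We conclude by Proposition~\ref{qproduct}, Lemma~\ref{lift}(ii) and Theorem~\ref{losev2}(i).
\end{proof}

We can now prove our main result. We use the fact that an inclusion $I\subset I'$ of prime ideals with $\Dim U/I=\Dim U/I'$ is an equality \cite{BK1}.

\begin{thm}\label{main}
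Let $\delta$ be a minimal datum.
\begin{enumerate}[(i)]
\item For $\xi,\eta\in\z$, we have $I_\delta(\xi)=I_\delta(\eta)$ if and only if $\eta\in W_\delta.\xi$.
\item For every closed subset $Z\subset\z$,
\[\{I\in\Prim U\mid I\supset I_Z,\ \Dim U/I=d\}=\{I_\delta(\xi)\mid\xi\in Z\}.\]
\item If $\delta$ is the datum of a sheet $S$, the Dixmier map is a homeomorphism from $S/G$ onto the locally closed set $\{I\in\Prim U\mid I\supset I_\z,\ \Dim U/I=d\}$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The condition is sufficient by Theorem~\ref{losev2}(i). Conversely, if the ideals are equal, then \eqref{chars} gives $p,p'\in F$ with $\chi_\delta(\xi,p)=\chi_\delta(\eta,p')=:\chi$. Both $A_p$ and $A_{p'}$ lie in $A_\chi$, so they are conjugate in $A_\chi$ by Proposition~\ref{pronormal}. Proposition~\ref{compare} shows that $(\delta,\xi)$ and $(\delta,\eta)$ are conjugate, which means that $\eta\in W_\delta.\xi$.

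(ii) The inclusion $\supset$ is clear. Let $I\supset I_Z$ be primitive. Its associated variety consists of nilpotent elements and lies in $\pi(Y)$, because $U/I_Z\subset\D_Z$. So it lies in $\pi(Y_0)=\overline{\Od_0}$. If $\Dim U/I=d$, it contains $e$, and $I_\dagger\neq\W$.

We have $I_\dagger\supset(I_Z)_\dagger$. By Proposition~\ref{qproduct} and the lying-over theorem, there is a point $(\xi,p)\in Z\times F$ such that $\chi_\delta(\xi,p)$ kills $I_\dagger$. As $I_\dagger$ is $Q$-stable and $Q$ is transitive on $F$, the map $I_\dagger\to(\D_\xi)_\dagger$ is zero. The image of $I$ in $\D_\xi$ is therefore killed by $(\cdot)_\dagger$, and it vanishes by Lemma~\ref{lift}(i). Thus $I\subset I_\delta(\xi)$, and the dimensions force equality.

(iii) By (i), (ii) and \eqref{borho}, the map is a bijection onto the stated set, which we call $\Omega$. By Corollary~\ref{trace}(ii), we may replace $S/G$ by $\z/W_\delta$.

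Since $\D$ is free over $\C[\z]$, for each $u\in U$ the set of $\xi$ with $u\in I_\delta(\xi)$ is closed. So the map is continuous. By (ii), it sends closed sets to closed subsets of $\Omega$. Hence it is a homeomorphism.

It remains to see that $\Omega$ is open in the closed set of primitive ideals containing $I_\z$. Let $K$ be the intersection of those which are not in $\Omega$. Each of them, say $I$, has a central character and satisfies $\Dim U/I<d$. We must show that no $I_\delta(\xi)$ contains $K$. This is the semicontinuity of the Gelfand--Kirillov dimension on $\Prim U$, that is, the closedness of $\{I\mid\Dim U/I<d\}$, for which we refer to \cite{BJo}.
\end{proof}

For Dixmier sheets, assertion (i) takes an elementary form.

\begin{cor}\label{corverma}
Let $\pp=\lf\oplus\nf$ be a parabolic subalgebra of a complex semisimple Lie algebra, and let $\xi,\eta\in\z$. The modules $U\otimes_{U(\pp)}\C_{\xi-\rho_\nf}$ and $U\otimes_{U(\pp)}\C_{\eta-\rho_\nf}$ have the same annihilator if and only if $\xi$ and $\eta$ are conjugate under $N_G(\lf)$.
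\end{cor}

\begin{Rqs}
\begin{enumerate}[-]
\item The infinitesimal character of $I_\lf(\xi)$ is $\xi+\rho_\lf$, where $\rho_\lf$ is half the sum of the positive roots of $\lf$. It does not separate the orbits of a sheet. In $\mathfrak{sl}_3$, the elements $\xi=\pm\frac12\operatorname{diag}(1,1,-2)$ are not conjugate, yet both give the infinitesimal character of the trivial module.
\item The semicontinuity quoted at the end of the proof serves only to show that the image is locally closed. The description of the image and the homeomorphism do not depend on it.
\end{enumerate}
\end{Rqs}

\section{Birational sheets}\label{secbir}

In this section, an adjoint orbit $\Od$ is always written as $\Od_\xi$ with $(\delta,\xi)$ birational and $\delta$ minimal. By Corollary~\ref{trace}(i),
\begin{equation}\label{OE}
\Od\cap\E\cong F
\end{equation}
as $A$-sets. We call $\deg\Od:=|F|$ the \emph{degree} of $\Od$.

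Up to conjugacy, $\E$ is the only Slodowy slice meeting $\Od$ in a non-empty finite set. Indeed, let $e'$ be the centre of such a slice. Transversality gives $\dim G.e'=d$. The contraction gives $e'\in\overline{\C^*\Od}\subset\pi(Y)$, so that $e'\in\overline{\Od_0}$. Hence $e'\in\Od_0$.

\subsection{Multiplicities}\label{secmult}

The equivalence of (i) and (ii) below is Losev's conjecture.

\begin{thm}\label{mult}
Let $\Od$ and $\Od'$ be adjoint orbits. The following conditions are equivalent.
\begin{enumerate}[(i)]
\item $\Od$ and $\Od'$ lie in the same birational sheet.
\item $\C[\Od]\cong\C[\Od']$ as $G$-modules.
\item There are $G$-stable algebras $\C[\overline{\Od}]\subset B\subset\C[\Od]$ and $\C[\overline{\Od'}]\subset B'\subset\C[\Od']$ which are isomorphic as $G$-modules.
\item Some Slodowy slice meets $\Od$ and $\Od'$ in non-empty finite sets which are isomorphic as $A$-sets.
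\end{enumerate}
\end{thm}

The proof uses the Grothendieck group $K$ of $G$-equivariant coherent sheaves on the nilpotent cone. By \cite{Be}, see also \cite{AV}, this group has the following two bases.
\begin{enumerate}[(a)]
\item For each nilpotent orbit and each irreducible equivariant vector bundle on it, take the class of one coherent equivariant extension to the closure of the orbit.
\item For each dominant weight $\lambda$, take the derived direct image of the corresponding line bundle on the Springer resolution.
\end{enumerate}
With a suitable sign convention, the multiplicity of a simple module $V$ in the class (b) indexed by $\lambda$ is the dimension of the $\lambda$-weight space of $V$. These numbers form a unitriangular matrix. Hence an element of $K$ is determined by its multiplicities, a principle due to Vogan.

\begin{proof}[Proof of Theorem \ref{mult}]
By Theorem~\ref{losev1}(iii), the grading of $\C[Y]$ induces a $G$-stable good filtration of $\C[\Od]$ with $\gr\C[\Od]=\C[\Ot_0]$. This gives (i)$\Rightarrow$(ii), as in \cite{Lo3}. The implication (ii)$\Rightarrow$(iii) is trivial.

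(iii)$\Rightarrow$(iv): Give $B$ the induced filtration. Then $\gr B$ is an equivariant $\C[\g]$-submodule of $\C[\Ot_0]$, isomorphic to $B$ as a $G$-module. The support of $\C[\Od]/B$ has dimension less than $d$, and so does that of its associated graded module $\C[\Ot_0]/\gr B$. Therefore $\gr B$ is a sheaf on $\overline{\Od_0}$ whose restriction to $\Od_0$ is the vector bundle with fibre $\C[F]$.

Expand the class of $\gr B$ in the basis (a). All orbits occurring lie in $\overline{\Od_0}$, and the coefficients at $\Od_0$ are the multiplicities of the $A$-module $\C[F]$. The same holds for $B'$, and the two classes coincide. Hence $\Od$ and $\Od'$ have the same nilpotent orbit $\Od_0$, and $\C[F]\cong\C[F']$.

Write $A=\prod A_i$, $F=\prod F_i$ and $F'=\prod F_i'$ according to the simple factors of $\g$. Taking invariants under all factors of $A$ but one gives $\C[F_i]\cong\C[F'_i]$. By Lemma~\ref{groups}(i), $F_i\cong F'_i$ for each $i$. Now (iv) follows from \eqref{OE}.

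(iv)$\Rightarrow$(i): By the uniqueness of the slice and \eqref{OE}, the two orbits have the same $\Od_0$, and $F\cong F'$. The covers $G\times^{G^e}F$ and $G\times^{G^e}F'$ are then isomorphic. By Theorem~\ref{losev1}(ii), the two minimal data are conjugate.
\end{proof}

\subsection{The orbit method map in exceptional types}\label{secJ}

Theorem~\ref{main}(i) shows that $J$ is injective on each birational sheet. We now compare different birational sheets.

\begin{thm}\label{fibres}
Let $\g$ be simple.
\begin{enumerate}[(i)]
\item If $J(\Od)=J(\Od')$ and $\deg\Od=\deg\Od'$, then $\Od=\Od'$.
\item A fibre of $J$ has at most $2$ elements in types $G_2,E_6,E_7$, at most $3$ in type $F_4$, and at most $5$ in type $E_8$.
\item The map $J$ is injective if and only if $\g$ is classical.
\end{enumerate}
\end{thm}

The failure of injectivity comes from the examples of Table~\ref{examples}. Roots $\alpha_i$, fundamental weights $\omega_i$ and coordinates $\varepsilon_i$ follow Bourbaki. A Levi subalgebra is given by its simple roots. In the last row, $\beta:=\alpha_1+\alpha_2+2\alpha_3+2\alpha_4+\alpha_5$, a root orthogonal to the roots of $\lf$.

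\begin{table}[ht]
\centering
$\begin{array}{|c|c|c|c|c|c|}
\hline
\g&\lf&\xi&\xi+\rho_\lf&\lambda&d\\ \hline
G_2&\{2\}&\omega_1/2&\alpha_1+\alpha_2&\omega_1&10\\
&\{1\}&\omega_2/2&2\alpha_1+\alpha_2&&\\ \hline
F_4&\{1,2,4\}&\omega_3/2&\varepsilon_1+\varepsilon_2-\varepsilon_4&\omega_3&40\\
&\{1,3,4\}&\omega_2/2&(3\varepsilon_1+\varepsilon_2-\varepsilon_3+\varepsilon_4)/2&&\\ \hline
E_6&\{1,2,3,5,6\}&\omega_4/2&2\alpha_1+2\alpha_2+3\alpha_3+3\alpha_4+3\alpha_5+2\alpha_6&\omega_4&58\\
&\{1,2,4,5\}&\beta/2&\alpha_1+2\alpha_2+\alpha_3+3\alpha_4+2\alpha_5&&\\ \hline
\end{array}$
\caption{Pairs of orbits with the same ideal, for the data $(\lf,0)$}\label{examples}
\end{table}

\begin{lm}\label{coincide}
In each of the three types of Table~\ref{examples}, the two rows give the same ideal $I_\lf(\xi)$.
\end{lm}

\begin{proof}
In each row, $\xi+\rho_\lf$ lies in the root lattice and has the same length as $\lambda$. This is the length of a short root in type $G_2$. Its square is $3$ in type $F_4$ and $6$ in type $E_6$, long roots having square length $2$. In each case $\lambda$ is the only dominant element of the root lattice of that length. So both ideals have infinitesimal character $\lambda$, and both lie in the unique maximal ideal $I_{\max}$ with this character.

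The element $2\lambda$ is the weighted Dynkin diagram of the orbit $G_2(a_1)$, $F_4(a_3)$ or $D_4(a_1)$ in the dual Lie algebra. By \cite[Appendix]{BV}, the associated variety of $I_{\max}$ is the closure of the Barbasch--Vogan dual of that orbit. The three orbits are self-dual, of dimensions $10$, $40$ and $58$. These are the values of $\Dim U/I_\lf(\xi)=\dim\g-\dim\lf$. Hence both ideals equal $I_{\max}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibres}]
(i) Let $p\in F$ and $\chi:=\chi_\delta(\xi,p)$. We first show that $A_p$ is self-normalizing in $A_\chi$. If $\gamma\in A_\chi$ normalizes $A_p$, then $a.p\mapsto a\gamma.p$ is an equivariant permutation of $F$ which preserves $\chi_\delta(\xi,\cdot)$. By Lemma~\ref{lift}(ii), it comes from a filtered automorphism of $\D_\xi$ over $U$. As $(\delta,\xi)$ is birational, this automorphism is trivial by Theorem~\ref{losev2}(ii). So $\gamma\in A_p$.

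Now suppose that $J(\Od')=J(\Od)$, and let $(\delta',\xi')$ be the pair of $\Od'$. Comparing associated varieties, we see that $\delta'$ also induces $\Od_0$. By \eqref{chars}, there is $p'\in F'$ with $\chi_{\delta'}(\xi',p')=\chi$. Both $A_p$ and $A_{p'}$ are self-normalizing in $A_\chi$. If the degrees agree, these groups have the same order, so they are conjugate in $A_\chi$ by Lemma~\ref{groups}(iii). Proposition~\ref{compare} then gives $\Od=\Od'$.

(ii) By the above, $\Od'\mapsto|A|/\deg\Od'$ embeds the fibre through $\Od$ in the set of orders of self-normalizing subgroups of $A_\chi$. The bounds follow from Lemma~\ref{groups}(iii).

(iii) For classical $\g$ the same bound is $1$, which is Losev's theorem.

Let $\g$ be of type $G_2$, $F_4$ or $E_6$. In each row of Table~\ref{examples}, the centralizer $\g^\xi$ has only factors of type $A$: it equals $\lf$ in the first five rows and is of type $A_5$ in the last. As $G$ is adjoint, the Levi subgroup $G^\xi$ has connected centre. It follows that the elements of $\Od_\xi$ have connected centralizers, so the pair $((\lf,0),\xi)$ is birational and $J(\Od_\xi)=I_\lf(\xi)$. In each type the two elements $\xi$ have different lengths. The two orbits are thus distinct, and they have the same image by Lemma~\ref{coincide}.

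In types $E_7$ and $E_8$, take a Levi subalgebra $\mf$ of type $E_6$. Add one generic element $\zeta$ of its centre to both elements $\xi$ of the table. The centralizers of the elements $\xi+\zeta$ lie in $\mf$ and are still of type $A$, so both pairs are birational. The Killing form still separates the two orbits.

By induction in stages, the two generalized Verma modules are induced from $\mf$-modules, and these have the same annihilator by Lemma~\ref{coincide}. The annihilator of an induced module depends only on that of the inducing module \cite[5.1.7]{Di}. So the two orbits have the same image under $J$.
\end{proof}

\begin{Rqs}
\begin{enumerate}[-]
\item In types $G_2$ and $F_4$, both orbits of Table~\ref{examples} are semisimple. So in these types no map $\g/G\to\Prim U$ given by \eqref{verma} on semisimple orbits, with $\lf=\g^\xi$, can be injective. In type $G_2$, the equality of the two ideals can also be read from the classical description of the primitive spectrum in rank two.
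\item The bound in Theorem~\ref{fibres}(ii) is attained in types $G_2$, $E_6$ and $E_7$. We do not claim that it is attained in types $F_4$ and $E_8$.
\end{enumerate}
\end{Rqs}

\end{document}
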